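\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\YY}{\mathcal Y}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mdr}{M_{\mathrm{dR}}}
\newcommand{\Mhod}{M_{\mathrm{Hod}}}
\newcommand{\Mdol}{M_{\mathrm{Dol}}}
\newcommand{\MB}{M_{\mathrm B}}

\title[Invariant subvarieties of isomonodromy equations]{Invariant subvarieties of isomonodromy equations in arbitrary rank}
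\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The de Rham and Betti moduli spaces of a curve are biholomorphic, and a subvariety is called bialgebraic if it is algebraic in both. For any family of curves and any rank, we describe the algebraic subvarieties of the relative de Rham space that are invariant under isomonodromy. Each is fibered in bialgebraic subvarieties, over a base on which the flow is linear. The main step is a non-abelian version of Ueno's theorem: a subvariety of $\Mdr(X,n)$ is bialgebraic exactly when its algebraic forms of top degree span a finite-dimensional space.

The proof degenerates the subvariety to the Higgs moduli space. The determinant connection gives an $L^2$ estimate for $\db$ that is uniform along this degeneration. In the limit, the estimate becomes the exactness of a Koszul complex on the Hitchin base, and a local cohomology argument then produces the required forms.
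\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $X$ is a smooth complex projective curve of genus at least two and $n$ is a positive integer. Taking monodromy identifies the moduli space $\Mdr=\Mdr(X,n)$ of flat bundles with the character variety $\MB=\MB(X,n)$. This Riemann--Hilbert map is a transcendental biholomorphism \cite{Sim94}. A closed algebraic subvariety of $\Mdr$ is \textbf{bialgebraic} if its image in $\MB$ is algebraic.

Now let $\mathcal X\to S$ be a smooth family of such curves over a smooth connected variety. Keeping the monodromy constant defines the \textbf{isomonodromy foliation} of $\Mdr(\mathcal X/S,n)$, which is algebraic \cite[Part II, Section~8]{Sim94}. A closed algebraic subvariety is \textbf{invariant} if it is a union of leaves. The Zariski closure of a leaf is invariant, so these subvarieties record all algebraic relations satisfied by solutions of the isomonodromy equations. One expects them to have a motivic explanation; see \cite{Litt,Lam}. Since a subvariety of motivic origin is bialgebraic, the first problem is the following.

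\begin{question}
To what extent are the fibers of an invariant subvariety bialgebraic?
\end{question}

Some exceptions must be allowed. In a constant family every subvariety of $\Mdr$ gives an invariant one. In rank one, a flat subbundle of the Hodge bundle gives an invariant family of vector groups, and its monodromy can be infinite \cite{CD}. In both examples the flow is linear.

Simpson proved that bialgebraic subvarieties in rank one are translates of subgroups \cite{Sim93}; Oswal \cite{Osw} and Pila--Tsimerman \cite{PT} gave other proofs. Invariant subvarieties in rank one belong to the theory behind the Mordell--Lang theorem for function fields \cite{Bui,PZ}. All of this work uses the group law. Beyond rank one, Watanabe \cite{Wat} and Cantat--Loray \cite{CL} treated the sixth Painlev\'e equation, Katzarkov--Pantev--Simpson \cite{KPS} found dense orbits for certain families, and Lam--Litt \cite{LL} studied families with vanishing non-abelian $p$-curvature. Our starting point is Hu's proof of Simpson's closedness conjecture \cite{Hu}, which uses the determinant connection to control the attracting fibers at infinity. We use the same connection to study an arbitrary subvariety at infinity.

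Our main result says that linear flows are the only exception.

\begin{theorem}\label{thm:main}
Let $\mathcal V\subset\Mdr(\mathcal X/S,n)$ be an invariant subvariety with irreducible fibers. There are a vector bundle $\mathcal G$ with an algebraic integrable connection on a dense open subset of $S$, and a horizontal rational map
\[
 \mathcal V\dashrightarrow\mathbb P(\mathcal G)
\]
over $S$, such that every component of a general fiber has bialgebraic closure.
\end{theorem}

The hypothesis on the fibers holds for each component of $\mathcal V$ after a finite \'etale base change.

The theorem comes from a statement about a single curve. Let $\lambda:\Mhod\to\CC$ be the moduli space of $\lambda$-connections with its $\CC^*$-action \cite{Sim97}, and let $h:\Mdol=\lambda^{-1}(0)\to\mathbb B$ be the Hitchin map. For an irreducible closed subvariety $V\subset\Mdr$ with resolution $\widetilde V$, put
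\[
 V_0:=\overline{\CC^*\cdot V}\cap\Mdol,\qquad
 P_k(V):=H^0(\widetilde V,K_{\widetilde V}^{\otimes k}).
\]
The sections are algebraic, with poles of any order at infinity.

\begin{theorem}\label{thm:ueno}
We have $P_1(V)\neq0$, and the following are equivalent.
\begin{enumerate}
\item $V$ is bialgebraic.
\item $\dim h(V_0)=\frac12\dim V$.
\item $P_1(V)$ is finite-dimensional.
\item $\dim P_k(V)=1$ for every $k\geq1$.
\end{enumerate}
For arbitrary $V$, the general fibers of the rational fibration defined by the spaces $P_k(V)$ are bialgebraic.
\end{theorem}

This is the analogue of Ueno's theorem that the Iitaka fibers of a subvariety of an abelian variety are translates of an abelian subvariety \cite{Ueno}. For individual solutions we obtain the following.

\begin{corollary}\label{cor:solutions}
Let $\sigma$ be a local isomonodromic section of $\Mdr(\mathcal X/S,n)$, and let $L$ be the field generated by its coordinates over $\CC(S)$. There is an intermediate field $L_0$, contained in a Picard--Vessiot extension of a finite extension of $\CC(S)$, such that $\operatorname{trdeg}(L/L_0)$ is the dimension of a bialgebraic subvariety through $\sigma(s)$ for general $s$. In particular this degree is even. If $L_0$ is algebraic over $\CC(S)$, the Zariski closure of $\sigma$ has bialgebraic fibers.
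\end{corollary}

We do not prove that bialgebraic subvarieties are motivic. Nor do we treat the converse problem, whether monodromy-invariant subvarieties of $\MB$ are algebraic in $\Mdr$.

Section~\ref{sec:energy} extends the rescaled energy continuously to $\Mdol$. Section~\ref{sec:model} introduces a semistable model of $V$ and proves (ii)$\Rightarrow$(i). Section~\ref{sec:estimate} derives the uniform $L^2$ estimate. In Section~\ref{sec:koszul} we pass to the limit and obtain an exact Koszul complex, from which Section~\ref{sec:forms} constructs elements of $P_1(V)$. The proofs are completed in Section~\ref{sec:proof}.

\section{The energy near the Dolbeault fiber}\label{sec:energy}

This section compares the energy of harmonic metrics with the algebraic structure of $\Mhod$. Related WKB results are proved in \cite{KNPS,Moc}. We need a uniform statement that allows nonreduced spectral curves.

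For a $\lambda$-connection $D$ and a Hermitian metric $H$, put $\varphi_H:=D-\lambda\partial_H$, where $\partial_H$ is the $(1,0)$-part of the Chern connection. The \textbf{energy} of $v\in\Mdr$ is $E(v):=\min_H\|\varphi_H\|_{L^2}^2$, computed on the semisimple representative. The minimizer is the harmonic metric, and $\frac12\varphi_H$ is its Higgs field \cite{Hit,Cor,Sim92}. The function $E$ is continuous, proper and plurisubharmonic. It is additive and is smooth at irreducible connections, so it is smooth on a dense Zariski open subset of any subvariety.

Fix a closed embedding $\MB\subset\CC^m$ and put $\ell:=\log(1+|\cdot|^2)$. We use the standard comparison
\begin{equation}\label{eq:betti}
 1+\sqrt E\asymp1+\ell .
\end{equation}
Indeed, the harmonic map is $O(\sqrt E)$-Lipschitz. Conversely, by the \L ojasiewicz inequality, every point has a semisimple representative whose generators have norm $e^{O(1+\ell)}$, and this gives an $O(1+\ell)$-Lipschitz equivariant map.

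Define $\psi:\Mhod\to[0,\infty)$ by
\[
 \psi(x):=|\lambda|^2E(\lambda^{-1}x)\quad(\lambda\neq0),\qquad
 \psi(x):=\int_X\sum_{k=1}^n i\,\xi_k\wedge\bar\xi_k\quad(\lambda=0),
\]
where the $\xi_k$ are the eigenvalues of the Higgs field. Thus $\psi(tx)=|t|^2\psi(x)$, and on $\Mdol$ the function $\psi$ comes from $\mathbb B$.

\begin{proposition}\label{prop:energy}
The function $\psi$ is continuous, and $(\lambda,\psi)$ is proper.
\end{proposition}

\begin{proof}
Consider a sequence with $\lambda\ne0$ tending to $x\in\Mdol$. After passing to a subsequence, its polystable representatives converge in Simpson's parameter scheme \cite{Nee}. So on a fixed smooth bundle $(\db,D)$ converges to a Higgs bundle with field $\theta$ representing $x$. We omit the index and put $R:=|\lambda|^{-1}$. In this proof $\varphi_H$ refers to the flat connection $\lambda^{-1}D$.

\smallskip
\noindent\textbf{Upper bound.}
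For a fixed metric $K$ we have $\lambda\varphi_K\to\theta$, so $\limsup\psi\leq\|\theta\|_K^2$. At each point of $X$, the function $K\mapsto|\theta|_K^2$ is geodesically convex with infimum $\sum|\xi_k|^2$. Local near-minimizers can therefore be glued by barycenters, and $\limsup\psi\leq\psi(x)$.

\smallskip
\noindent\textbf{The curvature of the harmonic metric.}
Let $H$ be harmonic and write $\frac12\varphi_H=P\,dz$ locally. If $Q$ is a holomorphic endomorphism of the associated Higgs bundle commuting with $P$, Hitchin's equation gives
\begin{equation}\label{eq:simpson}
 \partial_z\partial_{\bar z}|Q|^2\geq|[P^*,Q]|^2 .
\end{equation}
Taking $Q=P$ and using the upper bound, we get $\sup|P|=O(R)$ and $\|[P^*,P]\|_{L^2}=O(R)$. Thus $P/R$ is bounded and becomes normal in measure.

We may assume that its characteristic polynomial converges. On a disk avoiding a finite set, let $\nu_k$ be the distinct limiting eigenvalues and $\pi_k$ the corresponding spectral projectors of $P/R$. Put $Q_0:=P/R-\sum\nu_k\pi_k$. The bounded functions $|\pi_k|^2$ and $|Q_0|^2$ converge in measure to constants. By \eqref{eq:simpson}, $[P^*,\pi_k]$ and $[P^*,Q_0]$ tend to zero in $L^2_{\rm loc}$, hence so does $[P^*,P]/R$. The curvature $F_H$ of $\db+\partial_H$ is a constant multiple of $[P^*,P]\,dz\wedge d\bar z$. Using the $L^2$ bound near the finite set, we conclude that
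\begin{equation}\label{eq:curvature}
 \|F_H\|_{L^1}=o(R).
\end{equation}

\smallskip
\noindent\textbf{Lower bound.}
Fix $K$, write $H=Ke^s$, and let $s_1\le\dots\le s_n$ be the eigenvalues of $s$. Both metrics define $O(R)$-Lipschitz equivariant maps, so each $s_j$ has oscillation $O(R)$. Choose a smooth nondecreasing $\sigma:\mathbb R\to\mathbb R$ with $|\sigma|=O(R)$ and $\sigma'=1$ within distance one of all values of the $s_j$.

Put $T:=\partial_H-\partial_K=\varphi_K-\varphi_H$, so that $\db T=F_H-F_K$. As in the computation of Donaldson's functional \cite[Sections~4--5]{Sim88}, integration by parts gives, in a $K$-orthonormal eigenframe of $s$,
\[
 \int_X\sum_{j,k}\frac{\sigma(s_j)-\sigma(s_k)}{1-e^{s_k-s_j}}\,|T_{jk}|^2
 =\Bigl|\int_X\tr\bigl((F_H-F_K)\sigma(s)\bigr)\Bigr|=o(R^2).
\]
The coefficients are nonnegative, and are at least $e^{-L}$ when $s_j\geq s_k-L$ and $L\ge1$. Along a subsequence, at almost every point and for every $L$, we therefore have $\lambda T_{jk}\to0$ for the entries with $s_j\geq s_k-L$.

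Fix such a point. Along any further subsequence we may assume that the frames converge and that each $s_j-s_k$ converges in $[-\infty,\infty]$. Group the indices into blocks with finite differences. The quantity
\[
 |\lambda\varphi_H|_H^2=\sum_{j,k}e^{s_j-s_k}|(\lambda\varphi_H)_{jk}|^2
\]
is bounded. So $(\lambda\varphi_H)_{jk}\to0$ when $s_j-s_k\to+\infty$, and then $\theta_{jk}=0$. Thus $\theta$ is block triangular, and its diagonal blocks are the limits of those of $\lambda\varphi_H$. Schur's inequality for these blocks gives $\liminf|\lambda\varphi_H|_H^2\geq\sum|\xi_k|^2$. Fatou's lemma now proves continuity.

\smallskip
\noindent\textbf{Properness.}
Since $h$ is proper, $\{\lambda=0,\ \psi\leq c\}$ has a compact neighborhood $\mathcal N$. For small $\delta$, the set $\{|\lambda|\leq\delta,\ \psi\leq c\}$ misses $\partial\mathcal N$. Each of its points $x$ is joined inside it to $\lim_{t\to0}tx\in h^{-1}(0)$, which exists by \cite[Section~10]{Sim97}. Hence the set lies in $\mathcal N$, and homogeneity completes the proof.
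\end{proof}

\begin{lemma}\label{lem:growth}
Let $\overline V$ be a smooth compactification of $\widetilde V$, and let $\delta\le1$ be the distance to the boundary. Then $\log(2+E)\asymp\log(2/\delta)$ on $\widetilde V$.
\end{lemma}

\begin{proof}
The compact set $\{|\lambda|^2+\psi=1\}$ lies in a compact semialgebraic set $\mathcal K$ on which $|\lambda|^2+\psi>0$. By homogeneity, the semialgebraic function $v\mapsto\max\{|\lambda|^{-1}:\lambda v\in\mathcal K\}$ is comparable to $(1+E)^{1/2}$. It is therefore locally bounded and tends to infinity at the boundary. The \L ojasiewicz inequality applies.
\end{proof}

\section{The semistable model}\label{sec:model}

Fix an irreducible closed $V\subset\Mdr$ of dimension $d\geq1$, and put
\[
 B:=h(V_0),\qquad b:=\dim B,\qquad a:=d-b .
\]
In this section we equip a degeneration of $V$ with two structures, the determinant connection and almost holomorphic Hitchin coordinates, and we relate them.

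\subsection{The determinant connection}

Apply equivariant semistable reduction \cite{KKMS}, \cite[Lemma~5]{LX} to an equivariant compactification of $\overline{\CC^*\cdot V}$. This gives a smooth quasi-projective $\CC^*$-variety $\YY$, a function $\mu$ of weight one, and a projective generically finite map $\YY\to\Mhod$, equivariant for $t\mapsto t^N$, with $\lambda=\mu^N$. The fiber $Y_1=\widetilde V$ resolves $V$, and $Y_0$ is a reduced simple normal crossings divisor mapping onto $V_0$.

Unless stated otherwise, $\mu$ is small and positive, and constants do not depend on $\mu$. On $Y_\mu\simeq\widetilde V$ we have $\psi=\lambda^2E$. By Proposition~\ref{prop:energy}, the sets $Y_\mu\cap\{\psi\leq c\}$ lie in a fixed compact subset of $\YY$.

Let $\kappa$ be a theta characteristic and $\mathcal F$ the universal bundle. A negative power of $\det R\Gamma(X,\mathcal F\otimes\kappa)$ descends to an ample $\CC^*$-equivariant line bundle $\Theta$ on $\Mhod$. It is the GIT polarization of \cite{Sim94} when $X$ is polarized by $K_X$. Let $\omega_\Theta\geq0$ be the curvature form on $\YY$ of a Fubini--Study metric on $\Theta$.

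\begin{lemma}\label{lem:det}
There is a smooth $(1,0)$-form $A$ on $\YY$ with
\begin{equation}\label{eq:A}
 \db A=\lambda\,\omega_\Theta .
\end{equation}
Its pullback $\alpha$ to the components of $Y_0$ is holomorphic of weight $N$. Generically on each component, $\alpha$ is an average of forms $c_0\int_X\tr(\theta\wedge\delta\db)$ attached to families of Higgs bundles on generically finite covers. Here $c_0\ne0$ is a fixed constant and $\delta$ is the differential in the parameter.
\end{lemma}

\begin{proof}
By \cite[Lemma~2.1]{Hu}, the determinant line of a holomorphic family of flat bundles has a holomorphic connection $\nabla^{\det}$, compatible with isomorphisms and base change. For a family of $\lambda$-connections, its definition reads
\[
 \lambda\nabla^{\det}=\lambda\nabla^{\mathrm Q,H}+\frac1{2\pi i}\int_X\tr(\varphi_H\wedge\delta\db),
\]
with $\nabla^{\mathrm Q,H}$ the Quillen connection. So $\lambda\nabla^{\det}$ extends holomorphically across $\lambda=0$.

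Choose a family of flat bundles on a finite \'etale cover of a dense open subset of $\widetilde V$. Average $\nabla^{\det}$ over the sheets and pull back to $\YY\setminus Y_0=\widetilde V\times\CC^*$. This gives an invariant connection $\nabla$ on $\Theta$ over a dense open subset of $\YY$. By semistable reduction for good moduli spaces \cite[Appendix~A]{AHH}, the corresponding family of $\lambda$-connections extends over the generic point of any divisor after a further finite cover. Traces of regular forms are regular. Hence $\lambda\nabla$ is regular in codimension one, and so on $\YY$. Take for $A$ a suitable constant multiple of $\lambda(\nabla-\nabla^{\rm Chern})$.
\end{proof}

\subsection{Hitchin coordinates}

Choose homogeneous polynomials $f_1,\dots,f_b$ on $\mathbb B$ such that $f:B\to\CC^b$ is finite. Extend them holomorphically on charts of $\Mhod$, glue by a partition of unity, and pull back to $\YY$. The resulting smooth functions satisfy
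\begin{equation}\label{eq:beta}
 \db f_j=\lambda\beta_j
\end{equation}
with $\beta_j$ smooth and $\db$-closed. Write $df:=df_1\wedge\dots\wedge df_b$. For a function $\chi$ of $f$, write $\chi_j:=\partial\chi/\partial f_j$.

Since $\YY\to\Mhod$ is generically finite, some power of $\Theta$ on $\YY$ is the sum of an ample and an effective divisor. We can thus fix a K\"ahler form $\omega$ on $\YY$ such that, off a divisor $Z$,
\begin{equation}\label{eq:omega}
 \omega=\omega_\Theta+i\partial\db\tau .
\end{equation}
Here $\tau$ is a positive multiple of the logarithm of the norm of an equation of $Z$.

\begin{proposition}\label{prop:volume}
We have $b\geq a$. If $b=a$, then $V$ is bialgebraic.
\end{proposition}

\begin{proof}
Consider the closed form $\gamma:=i\sum df_j\wedge d\bar f_j+M\lambda^2\omega$ on a sublevel set of $\psi$ in $Y_\mu$. By \eqref{eq:beta}, for a large constant $M$ its $(1,1)$-part is positive, and its other parts have relative size $O(M^{-1/2})$. Thus, on every complex subspace of dimension $k$, the forms $\gamma^k$ and $(\gamma^{1,1})^k$ are comparable. The $df_j$ have bounded length for $\gamma^{1,1}$.

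By \eqref{eq:betti}, $w:=\lambda\ell$ is a nonnegative, uniformly bounded, smooth plurisubharmonic function there. Let $\chi$ be a cutoff function of $f$. It has compact support in a sufficiently large sublevel set, because $f$ is proper on $Y_0$. Put $T:=(dd^cw)^{k-1}\wedge\gamma^{d-k}$. Stokes' theorem and the Cauchy--Schwarz inequality bound both
\[
 \int\chi^2dd^cw\wedge T\qquad\text{and}\qquad
 \int\chi^2\,(dw\wedge d^cw+w\,dd^cw)\wedge T
\]
by $C\bigl(\int\chi^2dw\wedge d^cw\wedge T\bigr)^{1/2}\bigl(\int_{\operatorname{supp}\chi}\gamma\wedge T\bigr)^{1/2}$. Therefore
\[
 \int\chi^2(dd^cw)^k\wedge\gamma^{d-k}\leq C\int_{\operatorname{supp}\chi}(dd^cw)^{k-1}\wedge\gamma^{d-k+1}.
\]
Since $(\sum df_j\wedge d\bar f_j)^{b+1}=0$, we have $\gamma^d=O(\lambda^{2a})\,\omega^d$. Iterating with nested cutoffs gives
\[
 \int_{V\cap\{E\leq\lambda^{-2}\}}(dd^c\ell)^d\leq C\lambda^{a-b}.
\]
Let $\lambda\to0$. If $a>b$, then $V$ has volume zero, which is absurd. If $a=b$, the closed analytic set $V\subset\CC^m$ has finite Fubini--Study volume, and is algebraic by Bishop's theorem \cite{Bis}.
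\end{proof}

\subsection{The derivative of the energy}

Choose a nonzero polynomial $\Delta$ on $\CC^b$ with the following properties over $\{\Delta\neq0\}$: the map $B\to\CC^b$ is \'etale; every stratum of $Y_0$ is smooth over $\CC^b$; and the normalized reduced spectral curves form a smooth family over $B$. Put $B^\circ:=B\cap\{\Delta\ne0\}$. Then $\psi$ is smooth on $B^\circ$.

\begin{lemma}\label{lem:special}
After multiplying $\alpha$ by a nonzero constant, the forms $\sum_j\psi_j\beta_j$ and $\bar\alpha$ have the same class in $H^1(F,\OO_F)$ for every irreducible component $F$ of a fiber of $Y_0$ over $B^\circ$.
\end{lemma}

\begin{proof}
For a linear function $y$ on $\mathbb B$, define $\beta_y$ as in \eqref{eq:beta}. Together these forms give a class $\beta\in H^1(F,\OO)\otimes\mathbb B$. Near a connected component of the fiber, which is compact and reduced, every holomorphic function on the scheme $\{\mu^N=0\}$ has the form $\sum_{k<N}\mu^ky^{(k)}(f)$. The chosen extension of $y$ differs from such a sum by $\lambda$ times a smooth function. Applying $\db$ gives $[\beta_y]=\sum_j y^{(0)}_j[\beta_j]$. So $\beta$ takes values in the tangent space of $B^\circ$, and $\sum\psi_j[\beta_j]=\partial\psi(\beta)$.

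It suffices to compare the two classes on a general curve in a general $F$, after a finite cover $C$. We may thus assume that one of the families of Lemma~\ref{lem:det} extends to $X\times C$. Give it a Hermitian metric $H$, with Chern curvature $\mathbb F$.

Use the power sums $\tr\theta^k$ as coordinates on $\mathbb B$. Lift $C$ locally to Simpson's parameter scheme and extend $H$. There $\tr\theta^k$ has the smooth extension $\tr\varphi_H^k$, and the antiholomorphic derivative of $\varphi_H$ in the parameter is $-\lambda$ times the mixed component of $\mathbb F$. Comparing this with the chosen extension shows that, up to a common sign, the $k$th component of $\beta|_C$ is the K\"unneth component of $[k\tr(\theta^{k-1}\mathbb F)]$ in $H^0(K_X^k)\otimes H^1(C,\OO)$. Likewise $\alpha|_C$ is a fixed multiple of $\int_X\tr(\theta\wedge\mathbb F)$.

Take a cover $X'\to X$, of degree $e$, on which the eigenvalues $\xi_l$ are single-valued. On a modification of $X'\times C$, the bundle has a $\theta$-invariant flag with line bundle quotients $L_l$. The Atiyah class preserves this flag, so $\tr(\theta^k\mathbb F)$ is Dolbeault cohomologous to a fixed multiple of $\sum_l\xi_l^k\,c_1(L_l)$. Let $\dot\xi_l$ be the component of $c_1(L_l)$ in $H^{1,0}(X')\otimes H^{0,1}(C)$. Since $c_1(L_l)$ is real, we obtain, up to fixed nonzero constants,
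\[
 \beta|_C=\Bigl(k\sum_l\xi_l^{k-1}\dot\xi_l\Bigr)_k,\qquad
 \bar\alpha|_C=\frac1e\sum_l\int_{X'}i\,\dot\xi_l\wedge\bar\xi_l .
\]
The first expression is the variation of the power sums when $\xi_l$ varies by $\dot\xi_l$. It determines the sum of the $\dot\xi_l$ over each set of equal eigenvalues. The second is the resulting variation of $\psi$, as one sees by differentiating on the smooth family of normalized spectral curves.
\end{proof}

\section{The uniform estimate}\label{sec:estimate}

We now solve the $\db$-equation on $U_\mu:=Y_\mu\cap\{\psi<1\}$ with the loss of one power of $\lambda$. The use of \eqref{eq:A} follows Gromov's argument for K\"ahler forms with a bounded primitive \cite{Gro}.

Enlarge $Z$ so that $Y_\mu\setminus Z$ is affine and $\psi$ is smooth on it. Assume $\tau\leq0$ on the sets $U_\mu$. For a small constant $\varepsilon>0$, put
\[
 \rho:=(1-\psi)^2,\qquad v:=\varepsilon\lambda^2\tau,\qquad
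 \Psi:=-\log\rho+v+e^v-1,\qquad \partial_\Psi:=\partial-\partial\Psi\wedge\cdot\,.
\]
Norms and inner products refer to $\omega$ and $e^{-\Psi}$ unless another weight is named.

\begin{proposition}\label{prop:estimate}
Let $x$ be a smooth $(d,q)$-form with compact support in $U_\mu\setminus Z$. Then $x=x'+x''$ on $U_\mu$, where
\[
 \db x'=0,\qquad x''=\partial_\Psi\phi\wedge\omega^q,\qquad
 \|x''\|^2\leq\operatorname{Re}\langle x'',x\rangle,
\]
and $\phi$ has type $(d-q-1,0)$. If $q\geq1$, then $x'=\db u$. The forms
\[
 x',\quad x'',\quad\lambda u,\quad\lambda\phi,\quad d\phi,\quad df_j\wedge\phi,\quad
 \partial\log\rho\wedge\phi,\quad\partial v\wedge\phi
\]
all have norm at most $C\|x\|$ in $L^2(\rho)$.
\end{proposition}

\begin{proof}
Let $U'$ be a smooth strongly pseudoconvex domain, relatively compact in the Stein manifold $U_\mu\setminus Z$. Let $y=\phi\wedge\omega^k$, with $k\geq1$, be a $\db$-closed $(d,k)$-form that is smooth up to the boundary and lies in the domain of $\db^*$. The boundary condition is $\partial r\wedge\phi=0$, where $r$ defines $U'$. The norm $\|\db^*y\|$ is a fixed multiple of $Q:=\|\partial_\Psi\phi\|$.

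Let $T_\phi$ be the multiple of $\phi\wedge\bar\phi\wedge\omega^{k-1}$ for which $i\eta\wedge\bar\eta\wedge T_\phi=|\eta\wedge\phi|^2\,d\mathrm{vol}$ for all $(1,0)$-forms $\eta$. The Morrey--Kohn--H\"ormander formula, in the form given in \cite[Lecture~3]{Ber}, shows for any smooth weight that
\begin{equation}\label{eq:bochner}
 Q^2\geq\|\db\phi\|^2+\int i\partial\db\Psi\wedge T_\phi\,e^{-\Psi}.
\end{equation}
For our weight, \eqref{eq:omega} gives
\[
 i\partial\db\Psi\geq\tfrac i2\,\partial\log\rho\wedge\db\log\rho+ie^v\partial v\wedge\db v
 +\varepsilon\lambda^2\omega-2\varepsilon\lambda^2\omega_\Theta .
\]
Integrate the last term by parts using \eqref{eq:A}. The boundary condition removes the boundary term, and $A$ is bounded, so
\[
 \lambda^2\int\omega_\Theta\wedge T_\phi\,e^{-\Psi}\leq C\lambda\|\phi\|\,(\|\db\phi\|+Q).
\]
For small $\varepsilon$ this can be absorbed, and we find
\begin{equation}\label{eq:gap}
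 \lambda\|\phi\|+\|\db\phi\|+\|\partial\log\rho\wedge\phi\|+\|e^{v/2}\partial v\wedge\phi\|\leq CQ .
\end{equation}

Next let $G^2:=\sum\|\partial f_j\wedge\phi\|^2$, and apply \eqref{eq:bochner} with the weight $\Psi':=\Psi+\delta|f|^2$, where $0<\delta\le1$. We have $\|\partial_{\Psi'}\phi\|\leq C(Q+\delta G)$ and
\[
 i\partial\db|f_j|^2\geq i\partial f_j\wedge\overline{\partial f_j}+2\lambda\operatorname{Re}(i\bar f_j\,\partial\beta_j).
\]
After an integration by parts, the last term contributes $O(Q(Q+\delta G))$ by \eqref{eq:gap}. So $\delta G^2\leq C(Q+\delta G)^2$. A small $\delta$ gives $G\leq CQ$, and hence $\|df_j\wedge\phi\|\leq CQ$.

The $\db$-Neumann problem on $U'$ gives an orthogonal decomposition $x=x'+\db^*y$ with $x'$ and $y$ closed. Apply the estimates with $k=q+1$. For $q\geq1$, the case $k=q$ of \eqref{eq:gap} gives a solution of $\db u=x'$ with $\lambda\|u\|\leq C\|x'\|$. Now exhaust $U_\mu\setminus Z$ and take weak limits. The bounds hold in $L^2(\rho)$ because $e^{-\Psi}\geq e^ve^{-\Psi}\geq\rho$. Finally, an equation $dw=w'$ or $\db w=w'$ between $L^2$ forms extends across a divisor, by logarithmic cutoffs.
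\end{proof}

\section{The Koszul complex}\label{sec:koszul}

In this section we let $\mu\to0$ in Proposition~\ref{prop:estimate}. Call a stratum of $Y_0$ \textbf{dominant} if it maps onto $\CC^b$. For $b\leq p\leq d$, let $\HH^p$ be the space of tuples $z$ of algebraic $p$-forms on the dominant components such that
\begin{enumerate}
\item $df_j\wedge z=0$ for all $j$;
\item the entries of $z$ have the same pullback to each dominant double stratum.
\end{enumerate}
Over $B^\circ$, condition (i) says that $z=df\wedge z'$ for a relative holomorphic form $z'$. In particular $z$ is closed. Each $\HH^p$ is a graded $\CC[f]$-module with finite-dimensional graded pieces $\HH^p_m$. Multiplication by $\alpha$ gives a complex
\begin{equation}\label{eq:koszul}
 0\longrightarrow\HH^b\xrightarrow{\ \alpha\ }\HH^{b+1}\xrightarrow{\ \alpha\ }\cdots\xrightarrow{\ \alpha\ }\HH^d,
 \qquad \mathcal Q:=\HH^d/\alpha\wedge\HH^{d-1},
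\end{equation}
with the convention $\HH^{b-1}=0$.

\begin{proposition}\label{prop:koszul}
The complex \eqref{eq:koszul} is exact in degrees $p<d$. Every homogeneous element of $\mathcal Q$ has a representative that is a limit, as $\mu\to0$, of holomorphic $d$-forms on $U_\mu$ bounded in $L^2(\rho)$.
\end{proposition}

Limits are taken along subsequences, on compact subsets of the smooth locus of $U_0:=Y_0\cap\{\psi<1\}$. A sequence bounded in $L^2_{\rm loc}$ has a weak limit, which is $L^2_{\rm loc}$ on each component. Small neighborhoods of the singular locus of $Y_0$ meet $U_\mu$ in sets of small volume, so the convergence also holds for currents on $\YY$. We call it \textbf{strong} if the measures $|w_\mu|^2$ also converge to $|w|^2$. The product of a weakly and a strongly convergent sequence converges as a current.

\subsection{Integration along the Hitchin map}

Fix $z\in\HH^p$ and $k\geq0$, and put $\zeta:=\bar z\wedge\omega^k$. Let $\Omega\Subset B^\circ\cap\{\psi<1\}$ be a small ball. A function $\chi$ on $\Omega$ extends, as a function of $f$, to a neighborhood of $h^{-1}(\Omega)$ in $\YY$.

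\begin{lemma}\label{lem:stokes}
Let $\chi\in C_c^\infty(\Omega)$, and let $w_\mu$ be forms such that $d(\chi w_\mu)\wedge d\bar f$ converges as a current to $\Lambda\wedge d\bar f$, with $\Lambda\in L^2(Y_0)$. Then $\int\Lambda\wedge\zeta=0$.
\end{lemma}

\begin{proof}
Let $F=\bigcup F_i$ be a fiber over $\Omega$. The image of $H^*(F)\to\bigoplus H^*(F_i)$ consists of the tuples that agree on double strata \cite{Del}. By (ii), there are closed forms $\zeta_l$ near $h^{-1}(\Omega)$ in $\YY$, and holomorphic functions $c_l$ on $\Omega$, with $[\bar z']=\sum\bar c_l[\zeta_l]$ on every $F_i$. The form
\[
 \tilde\zeta:=d\bar f\wedge\sum_l\overline{c_l(f)}\,\zeta_l\wedge\omega^k
\]
is closed on this neighborhood. Stokes' theorem on $Y_\mu$ gives $\int\Lambda\wedge\tilde\zeta=0$.

On each component of $Y_0$ over $\Omega$, the forms $\zeta$ and $\tilde\zeta$ are closed and divisible by $d\bar f$, and they have the same classes on fibers. By the Poincar\'e lemma for $\partial$ on $\Omega$, their difference is $d(d\bar f\wedge\eta)$ with $\eta$ smooth. It pairs to zero with $\Lambda$, because $\Lambda\wedge d\bar f$ is $L^2$ and closed off a divisor.
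\end{proof}

The next lemma shows that the discriminant contributes nothing to such identities.

\begin{lemma}\label{lem:residue}
Let $T,T_1,\dots,T_b$ be direct images under $h$ of smooth forms of top degree on the dominant components of $U_0$. Suppose that $\sum\psi_jT_j$ has finite mass on $\{\psi\leq c\}$ for each $c<1$, and that
\begin{equation}\label{eq:div}
 \int\Bigl(\chi T+\sum_j\chi_jT_j\Bigr)=0
\end{equation}
for all $\chi\in C_c^\infty(B^\circ\cap\{\psi<1\})$. Then \eqref{eq:div} holds for $\chi=G(\psi)$ with $G\in C_c^1([0,1))$.
\end{lemma}

\begin{proof}
Choose a cutoff $\chi^0$ on $B\cap\{\psi<1\}$ that is locally a smooth function of $f$ and equals one near the support of $G(\psi)$. By polynomial approximation it suffices to treat $\chi=\chi^0\psi^l$. For $\operatorname{Re}s>1$, cutting off near $\{\Delta=0\}$ shows that \eqref{eq:div} holds for $|\Delta|^{2s}\chi$. That is,
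\[
 \int|\Delta|^{2s}\Bigl(\chi T+\sum\chi_jT_j\Bigr)
 =-s\int\frac{|\Delta|^{2s}}{\Delta}\,\chi^0\psi^l\sum\Delta_jT_j .
\]
The left side is holomorphic for $\operatorname{Re}s>0$ and continuous at $s=0$.

The function $\psi$ is the integral of a fixed smooth form on $T^*X$ over the spectral curve. So the integral on the right is the integral of $|\Delta|^{2s}\Delta^{-1}$ against a smooth compactly supported form on an analytic cycle, namely the fiber product of the dominant components with $l$ copies of the spectral curve. Such an integral continues holomorphically to a half-plane containing $s=0$. Indeed, on a resolution $\Delta$ is a monomial, and one integrates by parts in the holomorphic variables; see \cite{Ati}. Now let $s\to0$.
\end{proof}

\subsection{The limit of the weight}

Near $h^{-1}(\Omega)$, let $\psi^0$ be the extension of $\psi|_\Omega$ as a function of $f$, and put $r:=\psi-\psi^0$. By Proposition~\ref{prop:energy}, $r\to0$ uniformly as $\mu\to0$.

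\begin{lemma}\label{lem:weight}
Let $\phi_\mu$ be $(p-1,0)$-forms satisfying the bounds of Proposition~\ref{prop:estimate} with $\|x\|$ bounded, and let $\Phi_r$ be the weak limit of $\partial r\wedge\phi_\mu$. Then $h_*(\Phi_r\wedge\zeta)=0$ on $\Omega$ for $k=d-p$.
\end{lemma}

\begin{proof}
The currents $dd^cr$ are bounded below by $-C\omega$ and have locally bounded mass. Integration by parts therefore gives $dr\to0$ in $L^2$.

Let $e_\mu$ be the restriction of $\lambda^{-1}dr$ to the fibers of $f:Y_\mu\to\CC^b$. We claim that $e_\mu$ converges strongly. We may assume $a\geq1$. For $0\leq\chi\in C_c^\infty(\Omega)$, consider the closed form
\[
 \Pi:=i^{b^2}\chi\,df\wedge d\bar f\wedge\omega^{a-1}.
\]
By \eqref{eq:beta}, its $(d-1,d-1)$-part is at least $-C\lambda^2\omega^{d-1}$. Since $\int dd^c\psi\wedge\Pi=0$ and $dd^c\psi\ge0$, the measure $dd^c\psi\wedge\Pi$ has total variation $O(\lambda^2)$. Hence, for continuous $\eta\in W^{1,2}$,
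\begin{equation}\label{eq:vertical}
 \int d\eta\wedge d^c\psi\wedge\Pi=O(\lambda^2\sup|\eta|).
\end{equation}

The tangent planes of the fibers of $f$ are within $O(\lambda)$ of complex planes. On these fibers we thus have $\lambda^{-1}d^c\psi=Je_\mu+\varsigma+o(1)$ in $L^2$. Here $J$ is the nearby complex structure, normalized so that $d^c=Jd$, and $\varsigma$ is a smooth form built from the $\beta_j$. Taking $\eta=r$ in \eqref{eq:vertical} shows that $e_\mu$ is bounded and that
\[
 \int e_\mu\wedge(Je_\mu+\varsigma)\wedge\Pi\longrightarrow0 .
\]
Let $e_0$ be a weak limit. Taking $\eta$ smooth and supported away from the singular locus of $Y_0$ gives $\int d\eta\wedge(Je_0+\varsigma)\wedge\Pi=0$. The form $e_0$ is fiberwise exact, and divisors have capacity zero, so $e_0$ is an $L^2$ limit of the restrictions of such $d\eta$. Thus $\int e_0\wedge(Je_0+\varsigma)\wedge\Pi=0$. The norms of $e_\mu$ therefore converge to that of $e_0$, which proves the claim.

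Up to an error $O(\lambda|dr|)$, the form $\db r\wedge d\bar f$ depends only on the restriction of $dr$ to the fibers. So $\lambda^{-1}\db r\wedge d\bar f$ converges strongly to $\nu\wedge d\bar f$ for some $(0,1)$-form $\nu$. Let $\phi_0$ be the weak limit of $\lambda\phi_\mu$, which is holomorphic. Lemma~\ref{lem:stokes} applies to $w_\mu=r\phi_\mu$, with $\Lambda=\chi(\Phi_r+\nu\wedge\phi_0)$. Finally, $\nu\wedge\zeta=0$ for reasons of type.
\end{proof}

\subsection{Exactness}

\begin{proof}[Proof of Proposition~\ref{prop:koszul}]
Put $q=d-p$. Equip $\HH^p$ with the inner product given, up to a constant, by $\int_{U_0}(1-\psi)\,z_1\wedge\bar z_2\wedge\omega^q$. The fiber integrals depend only on the class of $\omega$, so different weights are orthogonal. The cohomology of \eqref{eq:koszul} is therefore represented by the $z\in\HH^p_m$ such that
\begin{equation}\label{eq:harmonic}
 \alpha\wedge z=0,\qquad z\perp\alpha\wedge\HH^{p-1}.
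\end{equation}

Fix such a $z$. Put $x:=z\wedge\omega^q$, extended by zero to the other components. Choose smooth $(d,q)$-forms $x_\mu$, compactly supported in $U_\mu\setminus Z$, that converge strongly to $x$ with $\|x_\mu\|\to\|x\|_{L^2(\rho)}$. Decompose them by Proposition~\ref{prop:estimate}. We will show that
\begin{equation}\label{eq:goal}
 \langle x'_\mu,x_\mu\rangle\to0\quad\text{if }q\geq1,\qquad
 \langle x''_\mu,x_\mu\rangle\to0\quad\text{for all }q .
\end{equation}
For $q\geq1$ this gives $x=0$. For $q=0$ it gives $\|x''_\mu\|\to0$, so the holomorphic forms $x'_\mu$ converge to $z$.

Below we use Lemma~\ref{lem:residue} with $G(t)=(1-t)^2$. This is justified by cutting off near $t=1$ and dominated convergence, since all our bounds hold in $L^2(\rho)$.

\smallskip
\noindent\textbf{Step 1: the exact part.}
Let $\Xi$ and $u_0$ be the weak limits of $du_\mu=\db u_\mu$ and $\lambda u_\mu$. Both are $\db$-closed. By \eqref{eq:beta}, $df_j\wedge u_\mu\to\beta_j\wedge u_0$. Lemma~\ref{lem:stokes} gives \eqref{eq:div} on $B^\circ$ for
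\[
 T:=h_*(\Xi\wedge\bar z),\qquad T_j:=h_*(\beta_j\wedge u_0\wedge\bar z).
\]
The form $\chi\bar z$ is $\db$-closed for every function $\chi$ on $B^\circ$. Hence these measures do not change if $\Xi$ and $u_0$ are replaced by smooth forms in the same Dolbeault classes. For the same reason, Lemma~\ref{lem:special} and \eqref{eq:harmonic} give
\[
 \sum\psi_jT_j=h_*(\bar\alpha\wedge u_0\wedge\bar z)=0 .
\]
By Lemma~\ref{lem:residue}, $\int\rho\,\Xi\wedge\bar z=0$. This is the first half of \eqref{eq:goal}.

\smallskip
\noindent\textbf{Step 2: the leading term of $\phi_\mu$.}
Let $\phi_0$ be the weak limit of $\lambda\phi_\mu$. It is holomorphic on each component of $U_0$, and $df_j\wedge\phi_0=0$.

It also satisfies (ii). Near a general point of a double stratum, take coordinates $(s_1,s_2,t)$ with $\mu=s_1s_2$. Let $c$ be the coefficient in $\lambda\phi_\mu$ of a monomial $dt_I$. By conformal invariance, the $L^2$ norm of $\partial c/\partial\bar s_1$ on the family of annuli is $O(\lambda)$. So the means of $c$ over circles at the two ends of the annulus differ by $O(\lambda|\log\mu|^{1/2})$ in $L^2(dt)$. In the limit these means are the two restrictions of $\phi_0$.

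A homogeneous holomorphic form on a component of $U_0$ extends to an algebraic form on the whole component. So the Fourier components of $\phi_0$ under $S^1\subset\CC^*$ belong to $\HH^{p-1}$.

\smallskip
\noindent\textbf{Step 3: the coexact part.}
Let $\Xi$, $\Phi_j$ and $\Phi_\psi$ be the weak limits of $d\phi_\mu$, $df_j\wedge\phi_\mu$ and $\partial\psi\wedge\phi_\mu$. Put
\[
 \zeta:=\bar z\wedge\omega^q,\qquad T:=h_*(\Xi\wedge\zeta),\qquad T_j:=h_*(\Phi_j\wedge\zeta).
\]
Lemma~\ref{lem:stokes} again gives \eqref{eq:div} on $B^\circ$. Since $\partial\psi^0=\sum\psi_j\partial f_j+\lambda\sum\overline{\psi_j\beta_j}$, Lemmas~\ref{lem:weight} and~\ref{lem:special} give
\begin{equation}\label{eq:chain}
 h_*(\Phi_\psi\wedge\zeta)=\sum\psi_jT_j+h_*(\alpha\wedge\phi_0\wedge\zeta).
\end{equation}
In particular $\sum\psi_jT_j$ has locally finite mass.

We reduce to smooth data as follows. On each dominant component, $\Xi$ and $\Phi_j$ have parts of types $(p,0)$ and $(p-1,1)$ only, and
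\[
 d\Xi=0,\qquad d\Phi_j=-df_j\wedge\Xi,\qquad\Phi_j^{p-1,1}=\beta_j\wedge\phi_0 .
\]
As $\Xi^{p-1,1}$ is $\db$-closed, there is a $(p-1,0)$-form $\eta\in W^{1,2}_{\rm loc}$ such that $\Xi^{p-1,1}-\db\eta$ is smooth. The forms $\Xi-d\eta$ and $\Phi_j-df_j\wedge\eta$ satisfy the same equations and have smooth $(p-1,1)$-parts. They are therefore smooth, by elliptic regularity.

The data $(d\eta,\,df_j\wedge\eta)$ contribute $\int d(\chi\eta)\wedge\zeta=0$ to \eqref{eq:div}. This includes $\chi=G(\psi)$, because the continuous plurisubharmonic function $\psi$ lies in $W^{1,2}_{\rm loc}$. Their contribution to $\sum\psi_jT_j$ is $h_*(\partial\psi\wedge\eta\wedge\zeta)$, which has locally finite mass. So Lemma~\ref{lem:residue} applies to the smooth remainder. With $\rho':=-2(1-\psi)$, we obtain
\begin{equation}\label{eq:total}
 \int\Bigl(\rho\,T+\rho'\sum\psi_jT_j\Bigr)=0 .
\end{equation}

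The forms $\partial v\wedge\phi_\mu$ are bounded, and are $O(\lambda)$ away from a divisor of $Y_0$, so they tend weakly to zero. Hence $\langle x''_\mu,x_\mu\rangle$ tends to a constant multiple of
\[
 \int(\rho\,\Xi+\rho'\Phi_\psi)\wedge\zeta=\int\rho'\,\alpha\wedge\phi_0\wedge\zeta,
\]
where we used \eqref{eq:chain} and \eqref{eq:total}. This vanishes by Step~2 and \eqref{eq:harmonic}.
\end{proof}

\section{Existence of algebraic forms}\label{sec:forms}

We first show that exactness forces $\mathcal Q$ to be large. We then turn elements of $\mathcal Q$ into algebraic forms on $\widetilde V$.

\begin{proposition}\label{prop:support}
The module $\mathcal Q$ is nonzero, and $\dim\operatorname{Supp}\mathcal Q\geq b-a$.
\end{proposition}

\begin{proof}
Let $\mathfrak m:=(f_1,\dots,f_b)$. We claim that
\begin{equation}\label{eq:local}
 H^i_{\mathfrak m}(\HH^p)_m=0\quad(m>0),\qquad H^b_{\mathfrak m}(\HH^b)_0\neq0 .
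\end{equation}

Let $W$ be a dominant component. By Takegoshi's harmonic theory \cite{Tak}, the map $z\mapsto[z\wedge\omega^q]$ identifies the $(d-q)$-forms on $W$ annihilated by all $df_j$ with $H^q(W,K_W)$. Over $\{\Delta\neq0\}$, condition (ii) defines a subvariation of the polarized variation of Hodge structure $\bigoplus H^{p-b}(F_i)$. Orthogonal projection onto it is holomorphic and equivariant, and it does not increase Hodge norms. Since holomorphic $L^2$ forms extend across divisors, $\HH^p$ is a graded direct summand of $\bigoplus_WH^{d-p}(W,K_W)$. In the same way $\CC[f]\,df$ is a direct summand of $\HH^b$, which gives the second half of \eqref{eq:local}.

By Koll\'ar's theorem \cite{Kol}, $Rf_*K_W\simeq\bigoplus R^qf_*K_W[-q]$. So $H^i_{\mathfrak m}(H^q(W,K_W))$ is a graded subquotient of $H^{i+q}_{f^{-1}(0)}(W,K_W)$. The latter is the graded dual of $H^{d-i-q}(W,\OO_W)$.

The weights of $H^*(W,\OO_W)$ are nonnegative, as in \cite{Tel}. Indeed, $W$ is filtered by the attracting sets of its fixed components. Local cohomology along one of them is built from the bundles $\operatorname{Sym}N_+^\vee\otimes\operatorname{Sym}N_-\otimes\det N_-$, where $N_\pm$ are the attracting and repelling normal bundles. Their sections have nonnegative weight. This proves \eqref{eq:local}.

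Now compute the local hypercohomology of \eqref{eq:koszul}, placing $\HH^{b+j}$ in degree $j$ and taking its part of weight $jN$. By \eqref{eq:local}, only $j=0$ contributes, and the result is nonzero in degree $b$. By Proposition~\ref{prop:koszul}, the complex is quasi-isomorphic to $\mathcal Q[-a]$. Hence $H^{b-a}_{\mathfrak m}(\mathcal Q)\neq0$.
\end{proof}

\begin{proposition}\label{prop:algebraize}
We have $\dim P_1(V)\geq\dim_\CC\mathcal Q$.
\end{proposition}

\begin{proof}
Take $k$ independent homogeneous elements of $\mathcal Q$. Along a sequence $\mu\to0$, Proposition~\ref{prop:koszul} gives $k$ holomorphic $d$-forms on $U_\mu\simeq\{E<\mu^{-2N}\}\subset\widetilde V$ with independent limits. Let $s$ be a linear combination of them whose coefficient vector has length one.

On each dominant component choose a small chart $\iota(w,t)$ of $\YY$, centered at a smooth point of $Y_0$, in which the function $\mu$ equals $t$ and $\psi<4^{-N}/2$. Let $I(t)$ be the sum over these charts of $\int|s|^2$, taken over the image of the open embedding $w\mapsto t^{-1}\iota(w,t)\in\widetilde V$. Then $\log I$ is subharmonic on an annulus $\mu/2\leq|t|\leq t_0$. We have $I\leq C$ on the inner circle, and $I(\mu)\geq c>0$. By the three circles theorem, the maximum of $I$ on the outer circle is at least $\mu^C$. Consequently, for every large fixed $E_0$,
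\begin{equation}\label{eq:doubling}
 \int_{E<\mu^{-2N}/2}|s|^2\leq\mu^{-C}\int_{E<E_0}|s|^2
\end{equation}
on the whole $k$-dimensional space. Choose a basis of this space that is orthonormal on $\{E<E_0\}$.

Let $\overline V$ be a compactification of $\widetilde V$ with normal crossings boundary, given in a polydisk by $t_1\cdots t_l=0$. If $E_0$ is large, the coefficient of a basis element is bounded on the set $|t_1|=\dots=|t_l|=1$. By \eqref{eq:doubling} and Lemma~\ref{lem:growth}, it is holomorphic and at most $\mu^{-C}$ on $\{|t_1\cdots t_l|\geq\mu^{1/C}\}$. Hadamard's convexity theorem then bounds it on this set by $C'|t_1\cdots t_l|^{-C'}$, with $C'$ independent of $\mu$.

A subsequence of the bases thus converges to $k$ orthonormal holomorphic forms on $\widetilde V$ with poles of finite order on $\overline V$. These forms are algebraic.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

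We first record an analytic description of $P_k(V)$. For $t\geq0$, let $P_{k,t}(V)$ be the space of holomorphic $k$-canonical forms $s$ on $\widetilde V$ such that
\begin{equation}\label{eq:intrinsic}
 \int_{\widetilde V}|s|^{2/k}(1+\ell)^{-t}<\infty .
\end{equation}
By \eqref{eq:betti} and Lemma~\ref{lem:growth}, this condition bounds the pole order on $\overline V$, and every algebraic form satisfies it for some $t$. So each $P_{k,t}(V)$ is finite-dimensional, and $P_k(V)=\bigcup_tP_{k,t}(V)$. Condition \eqref{eq:intrinsic} depends only on the image of $V$ in $\MB$.

\begin{proof}[Proof of Theorem~\ref{thm:ueno}]
The case of a point is trivial. Propositions~\ref{prop:support} and~\ref{prop:algebraize} show that $P_1(V)\neq0$, and that $P_1(V)$ is infinite-dimensional if $b>a$. With Proposition~\ref{prop:volume}, this gives (iii)$\Rightarrow$(ii)$\Rightarrow$(i).

Suppose that $V$ is bialgebraic. On a normal crossings compactification for the Betti structure, $\ell$ grows logarithmically. So \eqref{eq:intrinsic} forces $s$ to be a logarithmic $k$-canonical form there. This gives (iii). In particular every bialgebraic subvariety has even dimension.

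The ratio of two nonzero elements of $P_k(V)$ is now rational for both structures. If it were nonconstant, a component of one of its fibers would be bialgebraic of odd dimension. So (i) implies (iv), and (iv) clearly implies (iii).

For general $V$, let $D$ be the boundary of $\overline V$. The spaces $P_k(V)$ are the unions over $m$ of the spaces $H^0(k(K_{\overline V}+mD))$. For large $m$, the Iitaka fibrations of the divisors $K_{\overline V}+mD$ coincide, and this is the fibration in the statement. We may assume that it is a morphism. On a very general fiber $\overline L$, each of these divisors has Iitaka dimension zero \cite[Theorem~2.1.33]{Laz}. Thus $\overline L\setminus D$ has at most one independent algebraic form of top degree. It resolves a closed subvariety of $\Mdr$, which therefore satisfies (ii). In an algebraic family of subvarieties, $\dim h(V_0)$ is constant on a dense open set. So (ii) holds for the general fiber.
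\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Over a small ball in $S$, the Riemann--Hilbert map identifies all fibers $\mathcal V_s$ with one analytic subvariety of $\MB$. By \eqref{eq:intrinsic}, the finite-dimensional spaces $P_{k,t}(\mathcal V_s)$ are then independent of $s$.

Choose $k$ and finitely many relative $k$-canonical forms that define the fibration of Theorem~\ref{thm:ueno} on the generic fiber. Shrink $S$ so that they restrict to elements of $P_k(\mathcal V_s)$ for every $s$. For each integer $t$, the set of $s$ in the ball at which they all lie in $P_{k,t}$ is analytic. By Baire's theorem, one $t$ works on the whole ball. The forms are thus holomorphic functions of $s$ with values in a fixed finite-dimensional space.

The same is true of all their iterated Lie derivatives along the isomonodromy vector fields. These derivatives are rational relative forms, because the foliation is algebraic. They therefore span a finite-dimensional $\CC(S)$-vector space with an integrable connection. Let $\mathcal G$ be its dual, spread out over an open subset of $S$.

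Evaluation defines a horizontal rational map $\mathcal V\dashrightarrow\mathbb P(\mathcal G)$. On a general fiber, its linear system lies in $P_k(\mathcal V_s)$ and contains the chosen forms. So the components of its general fibers are the bialgebraic subvarieties given by Theorem~\ref{thm:ueno}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solutions}]
The Zariski closure $\mathcal V$ of $\sigma$ is invariant and has function field $L$. Replacing $\CC(S)$ by its algebraic closure in $L$, we may assume that the fibers are irreducible. Let $L_0$ be the function field of the image of $\mathcal V$ in $\mathbb P(\mathcal G)$. The image of $\sigma$ is spanned by a horizontal section of $\mathcal G$, so $L_0$ lies in the Picard--Vessiot field of $\mathcal G$. The remaining assertions follow from Theorems~\ref{thm:main} and~\ref{thm:ueno}.
\end{proof}

\end{document}
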